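# Automorphy of the Dwork family and of the deformed Barth–Nieto quintic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible hypergeometric motive with maximally unipotent monodromy is automorphic, in every rank and at every totally real parameter. This covers the Dwork family in all dimensions and the fourteen hypergeometric families of Calabi–Yau threefolds. We also treat the one-parameter deformation of the Barth–Nieto quintic. Over a given totally real field, at most finitely many fibres of each family are left out. The results follow from a theorem which transports automorphy along a congruence at an arbitrary prime, with no condition on the residual image or the local types.

## 1. Introduction

The Dwork family is the pencil of Calabi–Yau hypersurfaces
$$x_1^d+\dots+x_d^d=d\psi\,x_1\cdots x_d,\qquad \psi^d\neq0,1 .$$
Let $V_\psi$ be the part of the primitive middle cohomology fixed by the diagonal symmetries. It has rank $d-1$ and Hodge numbers $(1,\dots,1)$. For $d=5$ it is $H^3$ of the mirror quintic. A second family is
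$$X_a=\Big\{\sum_{i=0}^5x_i=0,\quad \sum_{i=0}^4\frac1{x_i}+\frac a{x_5}=0\Big\}\subset\mathbb P^5 .$$
Here $X_1$ is the Barth–Nieto quintic. For $a\ne0,1,9,25$, let $V'_a$ be the part of $H^3$ of a smooth model fixed by the cyclic permutations of $x_0,\dots,x_4$. It has Hodge numbers $(1,1,1,1)$ [HV, CdEvS].

Hulek, Spandaw, van Geemen and van Straten proved that $X_1$ is modular [HSGS], and this is now known for all rigid Calabi–Yau threefolds over $\mathbb Q$ [GY]. In the non-rigid case, $V_\psi$ and $V'_a$ are known to become automorphic over some unspecified extension [HSBT, PT]. Automorphy over the base field is known for certain decomposable or induced fibres [HV, DPS, Du], and for Dwork quintics under additional conditions [TY, Ya]. For hypergeometric motives of rank two see [MPV] and the work of Le Hung quoted there.

In this paper *automorphic* means attached to a regular algebraic cuspidal representation of $\mathrm{GL}_n$. Let $\chi=(\chi_1,\dots,\chi_n)$ be non-trivial characters of $\mu_d$. The hypergeometric system $H(\chi)$ at the parameter $t$ has Frobenius traces
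$$(-1)^{n-1}\sum_{x_1\cdots x_n=t}\ \prod_i\chi_i(1-x_i).\tag{1}$$

**Theorem 6.1.** *Let $F$ be an imaginary CM field containing $\mu_d$, and let $t\neq0,1$ lie in its maximal totally real subfield. If one member of $H(\chi)$ is irreducible, then $H(\chi)$ is automorphic over $F$.*

**Theorem 7.1.** *Let $F^+$ be totally real and $\psi,a\in F^+$.*

1. *$V_\psi$ is automorphic over $F^+$ if one of its members is irreducible over $F^+(\mu_d)$. This holds if $\psi$ is non-integral at a place prime to $d$, and for all but finitely many $\psi$.*
2. *$V'_a$ is automorphic over $F^+$ if its $2$-adic member is irreducible over $F^+(\mu_{2^\infty})$. This holds for all but finitely many $a$.*

In these cases the $L$-function is entire. Both theorems rest on the next one. We call a representation *full* if it is irreducible and its image in $\mathrm{PGL}_n$ has connected Zariski closure.

**Theorem 5.1.** *Let $r,r'$ be $p$-adic members of pure, regular, totally odd polarized compatible systems over a CM field $F$, with the same Hodge–Tate weights and the same semisimplified reduction. Suppose that $r'$ is full and that $r$ is irreducible over $F(\mu_{p^\infty})$. If $r'$ is automorphic, so is $r$.*

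The prime may be $2$, and the reduction may be trivial. The lifting theorems in arbitrary rank that we know of need a large residual image and potential diagonalizability [BLGGT], or else ordinarity, a multiplicity-free reduction and a Steinberg place [ANT]. For recent progress in small rank see [BLL, DT].

Section 3 joins local representations by families. Section 4 joins $r$ and $r'$ by a global family and shows that automorphy spreads along it. Section 5 removes the remaining local conditions, and Sections 6 and 7 contain the applications.

Several ideas are borrowed:

- the tensor product trick, from Harris and [BLGGT];
- lifting modulo high powers of $p$, from Ramakrishna and Fakhruddin–Khare–Patrikis;
- patching with ultrafilters near a characteristic zero point, from Scholze, Pan and Newton–Thorne;
- changes of type, from Skinner–Wiles and Taylor;
- connectedness of Hecke algebras, from Mazur, proposed as a route to functoriality by Dieulefait–Pacetti;
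- chains of hypergeometric congruences, from Darmon, used with an auxiliary wild prime in [MPV].

## 2. Systems and their tensor products

Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. When working $p$-adically we write $F_\infty=F(\mu_{p^\infty})$, $\epsilon$ for the cyclotomic character and $\bar r$ for the semisimplified reduction. Coefficient fields are enlarged freely. Rank one being class field theory, we assume $n\ge2$.

A *system* is a pure, regular, totally odd polarized weakly compatible system [BLGGT, §5.1]. It is *irreducible* if one member is. *Weight zero* means Hodge–Tate weights $0,\dots,n-1$. The *type* at a finite place is the Jordan type of the monodromy operator, and *Steinberg* means a single block.

To *enlarge $F$* is to compose it with a solvable totally real extension. We may prescribe finitely many completions and keep the images of the representations in play unchanged. This does not affect automorphy [CHT, Lemma 4.1.2], [BLGGT, Lemma 2.2.2]. After enlarging and twisting we have $r^c\cong r^\vee\epsilon^{1-n}$; such twists are suppressed. We use the following results.

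**(A)** A system is strictly compatible, and its Weil–Deligne representations are pure at all places. If it is irreducible, there is a Galois CM field $M$, which may be enlarged, with the following property. Outside a set of density zero, if the Frobenius of $\ell$ in $M$ is complex conjugation, then every $\ell$-adic member has reduction irreducible over $F(\zeta_\ell)$. See [PT, Theorems 1.7 and 2.1, Corollary 2.2] and [BLGGT, Proposition 5.3.2].

**(B)** Let $\ell\ge2(n+1)$ and $\zeta_\ell\notin F$. Consider regular, totally odd polarized, potentially diagonalizable $\ell$-adic representations with reduction irreducible over $F(\zeta_\ell)$. Their automorphy depends only on the polarized reduction. After enlarging $F$, such a reduction has a lift of this kind which lies in a system, has any prescribed regular weights, is crystalline at $\ell$, has prescribed types at finitely many other places, and is unramified elsewhere. See [BLGGT, Theorems 4.2.1, 4.3.1, 5.5.1]. Fontaine–Laffaille representations are potentially diagonalizable, and the class is closed under tensor products.

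**(C)** Let $I$ be induced from a conjugate self-dual Hecke character of a cyclic CM extension. If $r\otimes I$ is regular and irreducible, it is automorphic if and only if $r$ is [BLGGT, Lemma 4.2.2].

**(D)** Let $F/F^+$ be unramified at all finite places, let $4\mid[F^+:\mathbb Q]$, and let $W$ be a set of split places of even cardinality. There is a definite unitary group $G_W$ which is the unit group of a division algebra at $W$ and quasi-split at the other finite places. Regular algebraic conjugate self-dual cuspidal representations which are Steinberg at $W$ and unramified at inert places descend to $G_W$. Automorphic representations of $G_W$ have Galois representations satisfying local-global compatibility. We always take maximal level at $W$. If $W\ne\emptyset$, each representation of this level is a character or such a descent. See [CHT, §3.3] and [La].

**Lemma 2.1.** *(a) A member of a system with a Steinberg place is full.*

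*(b) Let $r'$ be full and $r\otimes r'$ regular. If $r$ is irreducible, irreducible over $F_\infty$, or full, then $r\otimes r'$ has the same property.*

*Proof.* (a) The monodromy group $G$ is reductive and contains a principal $\mathrm{SL}_2$ which acts irreducibly. Any element of $G$ can be changed by an element of $G^0$ so that it centralizes this $\mathrm{SL}_2$. It is then a scalar.

(b) Suppose the two monodromy groups shared a simple factor. A root of that factor would be a difference of weights in both representations. Then $r\otimes r'$ would have a repeated weight, contrary to regularity. So the derived group of the joint monodromy group contains $1\times G'^{\rm der}$, and the claims follow. ∎

We also use a consequence of purity and Bogomolov's openness theorem: $\epsilon$ has open image on the kernel of any finite set of projectivized $p$-adic members of systems.

## 3. The local geometry

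Let $K/\mathbb Q_\ell$ be finite. Two $p$-adic representations of $G_K$ are *connected* if, over a finite extension $K'$, they are specializations of one continuous representation over a normal affinoid domain $A$. If $\ell=p$ we require all specializations to be semistable.

We can shrink $A$ to make invertible any function which is non-zero at the two points. So we can prescribe the bases at these points. By enlarging $K'$ we can make the family trivial modulo $p$, and we can absorb an unramified twist of one endpoint.

Call a point *generic* if its Weil–Deligne representation has no non-zero map to its Tate twist over any finite extension. Pure representations are generic. Generic points are smooth on the semistable lifting ring [Al, Theorem 1.2.7]. Hence a chain of families with generic junctions lies on one irreducible component. An affinoid in the normalization of that component connects the ends of the chain.

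In this section we prove

**Theorem 3.1.** *Let $V,V'$ be $n$-dimensional, with pure Weil–Deligne representations of the same type.*

*(a) If $\ell\neq p$, they are connected.*

*(b) Let $\ell=p$, and let $V,V'$ have the same regular weights. Let $D$ be pure, potentially crystalline and isoclinic of dimension $n$, with sufficiently large gaps between its weights at every embedding. Then $V\otimes D$ and $V'\otimes D$ are connected.*

For (a), extend $K$ so that inertia acts through the same nilpotent $N$. Frobenius acts as $q^hZ$ and $q^hZ'$, where $h$ comes from an $\mathfrak{sl}_2$-triple and $Z,Z'$ commute with $N$. After an unramified extension all three factors are trivial modulo $p$. Now interpolate linearly between $Z$ and $Z'$.

For (b) we first forget the Galois action, and then join the underlying geometric objects in two steps.

### 3.1 Modifications

Let $L$ be the coefficient field, and assume that everything is semistable. Put $m=n^2$. After a twist, the filtration of $V\otimes D$ at $\tau$ jumps at $-\mu_{\tau,i}$, where $0\le\mu_{\tau,1}<\dots<\mu_{\tau,m}$. Write $\mu_i=(\mu_{\tau,i})_\tau$, and $\bar\mu_i$ for its average. Taking a root of the linearized Frobenius, write $\varphi=\sigma\otimes\Phi_V^{-1}$ with $\Phi_V\in \mathrm{GL}_n(L)$. Do the same for $D$, and for $V'$ with the same $N$ as $V$.

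Let $X$ be the Fargues–Fontaine curve of $\mathbb C_p$ and $X_A=X\times\operatorname{Sp}A$. For $\Phi\in\mathrm{GL}_m(A)$, let $\mathcal E(\Phi)$ be the bundle whose sections are the $x\in(B\hat\otimes A)^m$ with $\varphi x=\Phi x$. In rank one we write $\mathcal O(\lambda)$; it has slope $v(\lambda)$.

By [FF], every bundle on $X_L$ becomes a sum of such line bundles after enlarging $L$, and is determined by its slopes. Moreover $H^0(X_A,\mathcal O)=A$, and $H^1(X_A,\mathcal O(\lambda))=0$ for $\lambda\in L$ with $v(\lambda)\ge0$. The idempotents of $K\otimes L$ give a meaning to the divisors $\mu_i\infty$ and the elements $t^{\mu_i}$.

A *modification* over $A$ consists of a map $M:\mathcal O^m\to\mathcal E(\Phi)$, invertible outside $\infty$, and a *frame* $g\in\mathrm{GL}_m(B_{\rm dR}^+\hat\otimes A)$. The frame must carry $\bigoplus t^{\mu_i}B_{\rm dR}^+\hat\otimes A$ to the completion of the image of $M$. Only $g$ modulo a fixed power of $t$ matters.

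All our $\Phi$ will be compatible with the fixed $N$, so $G_K$ acts on $\mathcal E(\Phi)$ [FF, §10.3]. If $g\in\mathrm{GL}_m(K'\otimes A)$, then $g$ defines a filtration, and $H^0(\mathcal O^m)$ is a family of semistable representations of $G_{K'}$. Both $V\otimes D$ and $V'\otimes D$ arise in this way.

**Lemma 3.2.** *Every $g'$ close to $g$ is the frame of a modification $M'$ close to $M$. If the modifications of two representations are joined by a chain of modifications over normal affinoid domains, with generic $\Phi$ at the ends and junctions, then the representations are connected.*

*Proof.* Evaluation in the frame $g$ maps $H^0(\mathcal E(\Phi))$ to $\bigoplus(B_{\rm dR}^+\hat\otimes A)/t^{\mu_i}$. The map is onto because $H^1(\mathcal O)=0$, and its kernel is $A^m$. It splits because the target is a projective Banach module. So the kernel for a nearby $g'$ is free, with a basis $M'$ close to $M$. Then $\det M'$ is a multiple of $\det M$ by an element of $A$ close to $1$. Hence $M'$ is a modification.

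Since $\overline K$ is dense in $B_{\rm dR}^+$ [Co], we can approximate each frame of the chain by an algebraic one. At a junction, the two approximations are joined by a line segment of algebraic frames. This gives a chain of semistable families with generic junctions. ∎

**Lemma 3.3.** *Let $\Sigma_0,\Sigma_1:\mathcal O^{k-1}\to\mathcal O(\lambda)^k$ be subbundles on $X_L$. Then $(1-s)\Sigma_0+s\Sigma_1$ is a subbundle over some connected affinoid of the $s$-line containing $0$ and $1$.*

*Proof.* The maximal minors define a closed subscheme of $X_L\times\mathbb A^1$ which misses $s=0,1$. A divisor in it is defined by a polynomial $\sum f_is^i$ whose coefficients are sections of one line bundle, with $f_0$ nowhere zero. So that bundle is trivial and the $f_i$ lie in $L$.

The subscheme therefore consists of finitely many constant sections and closed points $(x_j,s_j)$. The residue field at $x_j$ has the same value group and residue field as $\mathbb C_p$. Hence $s_j$ lies in a small disc avoiding $0$ and $1$. Remove these discs, and similar ones around the constant sections, from the closed unit disc. ∎

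Linear interpolation, with discs removed in the same way, joins two frames of one modification. It also joins modifications which differ by a basis of $\mathcal O^m$ or by a triangular automorphism of the target.

### 3.2 Fixed Frobenius

**Lemma 3.4.** *Let $\Phi\in\mathrm{GL}_m(L)$ have slopes $v(\lambda_1)\le\dots\le v(\lambda_m)$, and suppose that $\delta_i=v(\lambda_i)-\bar\mu_i$ is decreasing. Then any two modifications of $\mathcal E(\Phi)$ are joined by a chain with constant $\Phi$.*

*Proof.* Identify $\mathcal E(\Phi)$ with $\bigoplus\mathcal O(\lambda_i)$, choosing the $\lambda_i$ so that no ratio is a root of unity. By Lemma 3.2 we may assume that both frames are algebraic for this diagonal model and have all minors invertible.

Put $\mathcal E_k=\bigoplus_{i>m-k}\mathcal O(\lambda_i)$ and $\mathcal K_k=\mathcal O^m\cap\mathcal E_k$. Then $\mathcal K_k$ is the bundle of a filtered $\varphi$-module whose subobjects are coordinate subspaces. A subobject of rank $i$ has degree at most $\delta_{m-i+1}+\dots+\delta_m$, with equality for $i=k$. By the Colmez–Fontaine theorem $\mathcal K_k$ is semistable. So $\mathcal K_k\cong\mathcal O(\nu_k)^k$, with the same $\nu_k$ for both modifications.

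Put $j=m-k+1$. The inclusion $\Sigma_k:\mathcal K_{k-1}\to\mathcal K_k$ has cokernel $\mathcal O(\lambda_j)(-\mu_j\infty)$, and
$$\mathcal E_k=\mathcal K_k(\mu_j\infty)+\mathcal E_{k-1}.$$
Join the two sequences $(\Sigma_k)$ by Lemma 3.3, and use this formula to define $\mathcal E_k$ over the affinoid. The cokernels are constant, as one sees from determinants. So $\mathcal E_k$ is an extension of $\mathcal O(\lambda_j)$ by $\mathcal E_{k-1}$, and it splits because the slopes increase. Splitting the $\Sigma_k$ at $\infty$ provides a frame. The endpoints are the given modifications, up to the changes listed after Lemma 3.3. ∎

The lemma applies to $\Phi_0\otimes\Phi_D$ whenever the slopes of $\Phi_0$ lie in a fixed bounded range. Indeed, these slopes change only at indices divisible by $n$, and there $\bar\mu_i$ has a large gap.

### 3.3 Moving Frobenius

Write $\Phi_V=\Phi_V^{\rm ss}u$ with $u$ unipotent. The family $\mathcal E(\Phi_V^{\rm ss}u^s)$ is trivialized by $u^{sy}$, where $y\in W(\overline{\mathbb F}_p)$ satisfies $\varphi y=y+1$. So we may assume
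$$\Phi_V=\bigoplus_ba_b\operatorname{diag}(1,p,\dots,p^{k_b-1}),$$
and likewise for $V'$ with the same $k_b$.

After an unramified twist, $(a_b)$ and $(a_b')$ lie in one connected component of a level set of the determinant. This component is a coset of a torus. Join the two points by a chain of small polyannuli along the segment between their valuations, with generic junctions. By Lemma 3.4 it suffices to construct one modification over each polyannulus $A$.

The target is $\mathcal E=\bigoplus\mathcal O(\lambda_i)$, with $\lambda_i\in A^\times$ of constant product. Let $\mathcal F=\mathcal O(\nu)^{m-1}$, where $v(\nu)$ is the mean of $\bar\mu_1,\dots,\bar\mu_{m-1}$. The large gaps give $v(\lambda_i)>v(\nu)$ for all $i$. A general filtration gives, as in Lemma 3.4, a constant modification $\mathcal O^{m-1}\to\mathcal F$ with weights $\mu_1,\dots,\mu_{m-1}$.

For $\lambda=\lambda_i/\nu$ and $z\ne0$ in the maximal ideal of $\mathbb C_p^\flat$, the series $\sum_{k\in\mathbb Z}\lambda^{-k}[z^{p^k}]$ is a section of $\mathcal O(\lambda)$. One of its terms dominates unless $(p-1)v([z])\in v(\lambda)p^{\mathbb Z}$. Since $v(\lambda)$ varies little on $A$, we can choose $2(m-1)$ such sections, of the required slopes, no two of which have a common zero.

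Use them as the entries of a bidiagonal matrix $\mathcal F\to\mathcal E$. This is a subbundle, with cokernel $\mathcal O(\mu_m\infty)$. Then $\mathcal O^{m-1}+\mathcal E(-\mu_m\infty)$ is an extension of $\mathcal O$ by $\mathcal O^{m-1}$, and so is trivial. A splitting at $\infty$ gives a frame. Lemma 3.2 now finishes the proof of Theorem 3.1. ∎

## 4. A lifting theorem

**Theorem 4.1.** *Let $r,r'$ be $p$-adic members of systems with $\bar r\cong\bar r'$. Assume that*

*(a) both are irreducible over $F_\infty$;*

*(b) the elements with distinct eigenvalues are dense in $r'(G_{F_\infty})$;*

*(c) $r$ and $r'$ are connected at every finite place.*

*If $r'$ is automorphic, so is $r$.*

We build an approximate family through $r$ and $r'$. We then correct it by allowing ramification at Taylor–Wiles places, and show that the resulting family lies in the support of a patched module.

### 4.1 An approximate family

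Let $\mathcal O$ be the coefficient ring, with uniformizer $\varpi$. Extend $r,r'$ to homomorphisms $G_{F^+}\to\mathcal G_n(\overline{\mathbb Q}_p)$ with the same multiplier [CHT, §2.1].

**Lemma 4.2.** *After enlarging $\mathcal O$ and conjugating, these take values in $\mathcal G_n(\mathcal O)$ and agree modulo $\varpi^2$.*

*Proof.* Choose a stable lattice with semisimple reduction. Its dual under the polarization is also stable. The midpoint of the two lattices is self-dual. Its reduction is a graded module of the first reduction, and so is semisimple.

The reduced pairing is determined by symmetric or alternating forms on the multiplicity spaces. Over $\overline{\mathbb F}_p$ these are unique, except that for $p=2$ a symmetric form of even rank need not be alternating. Such a form is the sum of $\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ and an alternating form. Rescale the first two basis vectors by $\eta,\eta^{-1}$ with $|\varpi|<|\eta|^2<1$. This makes the form alternating and does not change the reduced representation. So the two reductions agree, and we ramify $\mathcal O$ once more. ∎

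Let $\Gamma$ be the image of $(r,r',\epsilon)$. Choose finitely many topological generators of $\Gamma$, including the following:

- a complex conjugation for each real place;
- elements $h_i$ of $G_{F_\infty}$ which span $M_n$ under $r$ and under $r'$;
- an element $z$ of $G_F$ which is scalar under both, with $\epsilon(z)\ne1$.

Interpolate the matrices of each generator linearly in $T$, with $r$ at $T=0$ and $r'$ at $T=\varpi$. The results generate a closed subgroup $\mathfrak G\subset\mathcal G_n(\mathcal O[[T]])\times\mathbb Z_p^\times$, which maps onto $\Gamma$. The element $z$ remains scalar. Complex conjugations remain involutions, since they correspond to symmetric matrices.

Choose a connected affinoid $A_0$ in the open $T$-disc which contains both points and on which the $h_i$ span. Fix $c_1$ with $p^{c_1}M_n(A_0^\circ)\subset\sum pA_0^\circ h_i$. Put
$$c_0=c_1+\lceil v(2(\epsilon(z)-1))\rceil,\qquad k=2c_0+1,\qquad c=2c_0+k .$$
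These constants do not change when we enlarge $F$.

Let $S$ contain the $p$-adic places, the ramified places and one auxiliary place. Enlarge $F$ so that (D) applies, the places of $S$ split, and (c) gives families $\rho_v$ over affinoids $A_v$ for $v\in S$. We take these to be trivial modulo $p$ and to specialize to $r,r'$ in the chosen bases.

The product $A=A_0\hat\otimes\bigotimes A_v$ is a domain with two marked points $x,x'$. Let $\Lambda_1\subset A^\circ$ be the complete local Noetherian ring generated by $T$ and the entries of the $\rho_v$. Let $J_1$ be the ideal of $x,x'$ in $\Lambda_1$. Choose a power $\mathfrak b$ of the maximal ideal inside $p^{c+1}A^\circ$. The image $\overline{\mathfrak G}$ of $\mathfrak G$ modulo $J_1\cap\mathfrak b$ is an extension of $\Gamma$ by a finite $p$-group.

**Lemma 4.3.** *After enlarging $F$, the map $G_{F^+}\to\Gamma$ lifts to a surjection onto $\overline{\mathfrak G}$.*

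*Proof.* By induction we may assume that the kernel is a simple $\mathbb F_p$-module $M$. At each stage we send complex conjugations to conjugates of the chosen involutions. So the obstruction in $H^2(F^+,M)$ vanishes at the real places. Enlarging $F$ kills its other localizations.

Locally trivial classes in $H^1(M^*)$ are inflated from the splitting field of $M^*$. So corestriction from a disjoint extension of degree $p$ kills them. By duality, restriction to that extension kills the obstruction.

A class in $H^1(F^+,M)$ can be prescribed at the real places and at one new totally split place [NSW, (9.2.3)]. Twisting by such a class corrects the complex conjugations. It also makes the inertia at the new place meet $M$, so that the lift is onto. ∎

Call the resulting representation $\rho_0$. Enlarge $F$ so that $\rho_0$ is unramified outside $S$, and so that $\rho_0$ and $\rho_v$ are trivial modulo $\mathfrak b$ at each $v\in S$. They agree modulo $J_1$, and hence modulo $J_1\cap\mathfrak b$.

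Adjoin to $\Lambda_1$ the elements $\mathfrak b/p^c$ and the finitely many coefficients in $pA_0^\circ$ used in defining $c_1$. We obtain a complete local Noetherian domain $\Lambda\subset A^\circ$. Let $J$ be the ideal of $x,x'$ in $\Lambda$. Then $\rho_0$ is defined modulo $p^cJ$ and has finite image modulo $p^c$, and
$$p^{c_1}M_n(\Lambda)\subset\sum\Lambda h_i.\tag{2}$$

### 4.2 Correcting the family

For a split place $v\notin S$, let $\phi_v$ be a Frobenius element and $\tau_v$ a generator of the pro-$p$ quotient of inertia. For an $n$-tuple $a$ put $P_a(Y)=\sum_{i<n}a_iY^i$.

**Proposition 4.4.** *For each $N$ there is a set $Q_N$ of split places, of size independent of $N$, with $q_v\equiv1\bmod p^{N+k}$ and with the discriminants of the $r'(\phi_v)$ bounded away from $0$. There is also a representation $\rho_N:G_{F^+,S\cup Q_N}\to\mathcal G_n(\Lambda/p^NJ)$ which specializes to $r,r'$ and is conjugate to $\rho_v$ at $v\in S$. At $v\in Q_N$ its inertia acts through $\tau_v$, and*
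$$\rho_N(\tau_v)=1+P_{a_v}(\rho_N(\phi_v)),\qquad a_v\in(p^kJ)^n.\tag{3}$$

*Proof.* Put $\mathcal M=\operatorname{ad}\rho_0\otimes J/p^k$. Its Tate dual is $\mathcal M^*=M_n(\mathcal D)(1)$, where $\mathcal D$ is the Pontryagin dual of $J/p^k$.

By Hermite's theorem, $\rho_0\bmod p^k$ and all cocycles $G_{F,S}\to\mathcal M^*$ factor through one finite quotient. By (b), each element of the image of $G_{F_\infty}$ in this quotient lifts to some $\sigma\in G_{F_\infty}$ such that $r'(\sigma)$ has distinct eigenvalues. Let $Q_N$ contain one place for each chosen $\sigma$, with Frobenius tending to $\sigma$ as $N\to\infty$.

We impose the following local conditions in $H^1(F_v^+,\mathcal M)$. At $S$ we take zero, and at real places everything. At $Q_N$ we take the span of the unramified classes and the classes sending $\tau_v$ to a polynomial in $\rho_0(\phi_v)$.

We claim that $p^{c_0}$ kills the dual Selmer group. A class $\xi$ in it is unramified at $Q_N$ and satisfies $\operatorname{tr}(\rho_0(\phi_v)\xi(\phi_v))=0$ there. Hence $\operatorname{tr}(\rho_0(\sigma)\xi(\sigma))=0$ for all $\sigma\in G_{F_\infty}$.

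Let $G'\subset G_F$ be the kernel of $(\rho_0\bmod p^k,\epsilon)$. For $g\in G'$, compare $\sigma=gh_i$ with $\sigma=h_i$. This gives $\operatorname{tr}(h_i\xi(g))=0$, and (2) gives $p^{c_1}\xi|_{G'}=0$. The element $z$ is central in $G_F/G'$ and acts on $\mathcal M^*$ by $\epsilon(z)$. So $\epsilon(z)-1$ kills $H^1(G_F/G',\mathcal M^*)$. Passing from $F$ to $F^+$ costs a factor $2$, and the claim follows.

Apply Poitou–Tate duality to the finite quotients of $\mathcal M$. It shows that $p^{c_0}$ kills both the locally trivial classes in $H^2(\mathcal M)$ and the cokernel of the map from $H^1(\mathcal M)$ to the local groups modulo the local conditions.

Now let $\rho$ be a solution modulo $p^jJ$, where $c\le j<N$. We start with $\rho_0$ and $a_v=0$. The solution lifts locally modulo $p^{j+k}J$. At $S$ use $\rho_v$, at real places lift a symmetric matrix, and at $Q_N$ lift $\rho(\phi_v)$ and $a_v$.

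So the global obstruction is locally trivial, and $p^{c_0}$ kills it. This means that $\rho\bmod p^{j-c_0}J$ lifts modulo $p^{j+k-c_0}J$. Giving up a further $c_0$ powers of $p$ multiplies the local discrepancies by $p^{c_0}$, and a global cocycle then corrects them. The local conditions preserve (3), because $a_v\equiv0\bmod p^k$.

We obtain a solution modulo $p^{j+1}J$ which is congruent to $\rho$ modulo $p^{j-2c_0}J$. In particular it is still congruent to $\rho_0$ modulo $p^kJ$, so we can iterate. ∎

### 4.3 Patching

Fix an interval containing the weights. For $v\mid p$ let $\mathfrak J_v\subset\mathcal O[[G_{F_v}]]$ be the annihilator of all semistable representations with weights in this interval. By Liu's theorem [Li], a representation killed by $\mathfrak J_v$ is semistable.

Let $P_N$ be the universal ring for the following data: tuples $a_v$ $(v\in Q_N)$ in the maximal ideal, and a conjugate self-dual determinant [Ch] of $G_{F,S\cup Q_N}$ lifting $\bar r$. We require inertia at $Q_N$ to act through the $\tau_v$. We also require the kernel of the determinant to contain the $\mathfrak J_v$ and the elements $\tau_v-1-P_{a_v}(\phi_v)$. Define $P_0$ in the same way with $Q=\emptyset$. Then $P_N/(a)=P_0$.

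Fix a non-principal ultrafilter, and let $P_\infty$ be the completion of the ultraproduct of the $P_N$. It is a Noetherian algebra over $R=\mathcal O[[a]]$, with $P_\infty/(a)=P_0$. The $\rho_N$ give a map $P_\infty\to\Lambda$. Its kernel is a prime ideal contained in the ideals of both $x$ and $x'$.

The tangent space of $P_0[1/p]$ at $x'$ embeds in $H^1_f(F^+,\operatorname{ad}r')$, by purity and Liu's theorem. Conditions (a) and (b) make $r'(G_{F_\infty})$ enormous, so this group vanishes [NT, Theorem A]. Hence
$$\text{the variables }a\text{ generate the maximal ideal of }P_{\infty,x'}.\tag{4}$$

Let $M_N$ be the space of integral forms on $G_\emptyset$ of the weight of $r'$, localized at $\bar r$. The level is Iwahori at $p$, and small enough at $S$ to be neat and to contain $r'$. At $v\in Q_N$ it is the subgroup of the Iwahori group with quotient $(k_v^\times(p))^n$. Let $M_0$ be the corresponding space for $Q=\emptyset$.

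The module $M_N$ is free over the group ring of the diamond operators $1+s_{v,j}$, and its coinvariants are the forms of Iwahori level. There are commuting Hecke operators $U_{v,j}$ such that $(U_{v,j},1+s_{v,j})$ are the joint eigenvalues of $(\phi_v,\tau_v)$ [ACC, §2.2]. Put
$$\Delta=\prod_v\prod_{i\ne j}(U_{v,i}-U_{v,j})(U_{v,i}-q_vU_{v,j}),\qquad \widetilde M_N=M_N[[a]]\big/\big(s_{v,j}-P_{a_v}(U_{v,j})\big).$$

On an eigenform with $\Delta\neq0$, the representation at $v$ is a sum of characters with distinct values on $\phi_v$. So Lagrange interpolation expresses $\tau_v$ in terms of $\phi_v$. It follows that $\Delta^2(\tau_v-1-P_{a_v}(\phi_v))$ lies in the kernel of the Hecke determinant on $\widetilde M_N$. Therefore $P_N$ acts on $\Delta^{2n}\widetilde M_N$.

Let $\widetilde M$ be the inverse limit over $j$ of the ultraproducts of the $\widetilde M_N/(\varpi,a)^j$. In the limit the $M_N$ become topologically free over $\mathcal O[[s]]$. The substitution $s\mapsto s-P_a(U)$ is a change of variables on the associated graded module. Hence $\widetilde M\cong\mathcal V[[a]]$ as an $R$-module, where $\mathcal V$ is the patched space of Iwahori level. It is complete and torsion-free, but may have infinite rank.

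We cut out a finite part. The Hecke algebra at $v$ has a basis $T_w$ which satisfies the braid relations and $T_w^2=q_v+c_wT_w$ for simple reflections $w$ [Vi]. Here $c_w$ is a multiple of the norm element of a cyclic diamond group of order at least $p^N$. So $q_v\to1$ and $c_w\to0$, and in the limit the $T_w$ satisfy the relations of a group.

Thus $\mathfrak S=\prod_vS_n$ acts on the patched forms, permuting the pairs $(U_{v,j},s_{v,j})$. It therefore acts $R$-linearly on $\widetilde M$ and commutes with the Hecke determinant. Put $e=\sum_{w\in\mathfrak S}w$. On $\mathcal V$ it is the trace to hyperspecial level. So $e\mathcal V\subset M_0$, and $e$ acts on $M_0$ as $|\mathfrak S|$.

**Lemma 4.5.** *$e\widetilde M$ is finite and torsion-free over $R$.*

*Proof.* Choose a linear map $\mathcal V\to\mathcal O^b$ which is injective on $M_0$, and extend it to $\widetilde M\to R^b$. Let $0\ne y\in e\widetilde M$. Since $ey=|\mathfrak S|y$, the terms of $y$ of lowest degree in $a$ have coefficients in $M_0[1/p]$. So the image of $y$ is non-zero, and $e\widetilde M$ embeds in $R^b$. ∎

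The module $M^\flat=\Delta^{2n}e\widetilde M$ is therefore finite and torsion-free over $R$, and $P_\infty$ acts on it. Since $\Delta(x')\neq0$, its image in $\mathcal V$ contains an eigenvector for $r'$. So $x'$ lies in its support.

By going-down, the support has dimension $\dim R-1$ at $x'$. Together with (4), this shows that $P_{\infty,x'}$ is regular and acts faithfully on $M^\flat_{x'}$. Hence the kernel of $P_\infty\to\Lambda$ lies in the support, and so does $x$.

Finally, $e/|\mathfrak S|$ is an idempotent. So $(M^\flat/aM^\flat)[1/p]$ is a Hecke-equivariant quotient of $e\mathcal V[1/p]=M_0[1/p]$. Thus $r$ occurs in $M_0$. As $r$ is irreducible, the base change to $\mathrm{GL}_n$ is cuspidal. This proves Theorem 4.1. ∎

## 5. Congruences between systems

**Theorem 5.1.** *Let $r,r'$ be $p$-adic members of systems with the same weights and with $\bar r\cong\bar r'$. Let $r'$ be full and automorphic, and let $r$ be irreducible over $F_\infty$. Then $r$ is automorphic.*

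We first treat equal types. We then equalize the types by tensoring with automorphic representations, and show that these factors can be removed again.

**Proposition 5.2.** *Theorem 5.1 holds if $r$ and $r'$ have the same type at every finite place.*

*Proof.* Choose a cyclic CM extension $E=FE^+$ of degree $n$, disjoint from the fields in play, with one place above each $p$-adic place of $F$. Let $\theta$ be a conjugate self-dual character of $G_E$. Above each embedding in a CM type of $F$, we give it the weights $2H,4H,\dots,2^nH$, with $H$ large. Put $I=\operatorname{Ind}\theta$. It is isoclinic at $p$, so $r\otimes I$ and $r'\otimes I$ are connected everywhere by Theorem 3.1.

Let $\eta$ be the ratio of the products of the conjugates of $\theta$ over two distinct cosets of a subgroup of $\operatorname{Gal}(E/F)$. It has a non-zero weight and satisfies $\eta^c=\eta^{-1}$. So it has infinite order over $E(\mu_{p^\infty})$. This has two consequences. Both tensor products are irreducible over $F_\infty$. Also, elements with distinct eigenvalues are dense in $I(G_{F_\infty})$.

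The Zariski closure of $(r',I)(G_{F_\infty})$ contains $G'^{\rm der}\times1$, where $G'$ is the monodromy group of $r'$. The weights of $G'^{\rm der}$ are distinct. So $r'\otimes I$ satisfies condition (b) of Theorem 4.1. Apply that theorem, and use (C) in both directions. ∎

From now on $W\neq\emptyset$. We identify a cuspidal representation with its system, and call it *$W$-minimal* if it is Steinberg at $W$ and has no monodromy elsewhere.

**Lemma 5.3.** *Let $\pi$ be an automorphic representation of $G_W$, with $W$ prime to $p$. After enlarging $F$, in every weight there is a $W$-minimal $\Pi$ congruent to $\pi$ modulo $p$.*

*Proof.* Enlarge $F$ so that $\pi$ has Iwahori level, with $q_v\equiv1$ modulo a large power of $p$ at the ramified places $v\nmid p$. At those outside $W$, use a character of the Iwahori group with distinct components of $p$-power order.

At $v\mid p$ use the group $1+\varpi_v^jM_n$, with $j$ large. On it take a character trivial on $1+\varpi_v^{j+1}M_n$, given by a residual matrix with irreducible characteristic polynomial. This forces $\Pi_v$ to be supercuspidal [Ca].

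The level is neat, and modulo $\varpi$ it acts trivially through these characters and on the weight lattices. So the eigenvalues of $\pi$ occur in the reduction of the new space, and they lift. The lift is not a character, and the chosen types exclude monodromy outside $W$. ∎

**Lemma 5.4.** *Two cuspidal representations of weight zero, which are unramified twists of Steinberg at $W$ and unramified elsewhere, are joined by a chain of congruences through $W$-minimal representations of weight zero.*

*Proof.* Let $X_u$ be the class set of $G_W$ with Iwahori level at a split place $u$ and maximal level elsewhere. By strong approximation, a finite set of standard Hecke correspondences, independent of $u$, makes $X_u$ a connected graph.

Choose a prime $\ell>n$ larger than their degrees and prime to the orders of the finite subgroups of $G_W(F^+)$. Choose $u$ with $q_u\equiv1\bmod\ell$, and a character of the Iwahori group with distinct components of order $\ell$. All eigenforms of this type are $W$-minimal. Each of the given representations is congruent modulo $\ell$ to one of them.

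It remains to show that the Hecke algebra of this type, over the integers of a large number field, has connected spectrum. The forms have a basis indexed by $X_u$, which is orthogonal for the Petersson product at every complex embedding. An idempotent of the Hecke algebra is an orthogonal projection. Its diagonal entries are algebraic integers with all conjugates in $[0,1]$, so they are $0$ or $1$. Hence the idempotent is diagonal.

The Hecke matrix entry along an edge is a non-empty sum of fewer than $\ell$ roots of unity of order dividing $\ell$. It is therefore non-zero. So the idempotent is constant along edges, and equals $0$ or $1$. ∎

**Proposition 5.5.** *Let $\mathcal R$ be an irreducible system and $\Pi$ an automorphic system with a Steinberg place. If $\mathcal R\otimes\Pi$ is regular, it is automorphic if and only if $\mathcal R$ is.*

*Proof.* The product is irreducible by Lemma 2.1. By (A), choose a large prime $\ell$ at which (B) applies to it and to both factors. After enlarging $F$, use (B) to replace the factors by congruent ones:

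- $\mathcal R_1$ has a Steinberg place and widely spaced weights;
- $\Pi_1$ has weight zero, is Steinberg at a set $W$, and is unramified elsewhere.

By (B), it suffices to treat $\mathcal R_1\otimes\Pi_1$.

Choose $I$ as in (C), of the rank of $\Pi$, such that $\mathcal R_1\otimes I$ is regular and irreducible. Choose another large prime $\ell'$ at which (B) applies. Lift the reduction of $I$ to an automorphic $\Pi_2$ with the same properties as $\Pi_1$. By (B) and (C), $\mathcal R_1\otimes\Pi_2$ is automorphic if and only if $\mathcal R_1$ is.

Now join $\Pi_1$ to $\Pi_2$ by Lemma 5.4, and tensor the chain with $\mathcal R_1$. All terms are full by Lemma 2.1, and they have the same weights and types. So Proposition 5.2 applies to every link, in both directions. ∎

*Proof of Theorem 5.1.* Choose $W$ away from $p$ and from the ramification of $r,r'$. Apply (B) to induced representations at a large prime. This gives automorphic systems $\Pi,\Pi'$ of rank $n$ which are Steinberg at $W$ and elsewhere have the types of $r,r'$ respectively. We space the weights of $\Pi$ widely, and those of $\Pi'$ much more widely.

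By Lemma 5.3 there are $W$-minimal $\Pi_0\equiv\Pi$ and $\Pi_0'\equiv\Pi'$ modulo $p$, of the same respective weights. The regular representations
$$r'\otimes\Pi\otimes\Pi_0'\qquad\text{and}\qquad r\otimes\Pi_0\otimes\Pi'$$
have the same reduction, weights and types. The first is full, and it is automorphic by Proposition 5.5. The second is irreducible over $F_\infty$, so it is automorphic by Proposition 5.2. Two further applications of Proposition 5.5 show that $r$ is automorphic. ∎

**Corollary 5.6.** *A $p$-adic member of a system is automorphic if it is irreducible over $F_\infty$ and its semisimplified reduction is trivial.*

*Proof.* We may adjoin $\zeta_p$ to $F$. The trivial representation of $G_W$ then has trivial reduction. Lemma 5.3 gives a congruent $\Pi$ of the required weight, and $\Pi$ is full. Apply Theorem 5.1. ∎

## 6. The hypergeometric systems

Let $F\supset\mu_d$ and $t\in F^+\setminus\{0,1\}$. Put $Y=\{x_1\cdots x_n=t,\ x_i\ne1\}$ and
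$$H(\chi)=H^{n-1}_c\big(Y_{\overline F},\ \textstyle\bigotimes\mathcal L_{\chi_i}(1-x_i)\big)^{\rm ss}.$$
By [Ka1, §8.4], this is pure of rank $n$ and weight $n-1$, the other cohomology groups vanish, and forgetting supports is an isomorphism. As $t$ varies, the monodromy at $t=0$ is maximally unipotent. So the Hodge–Tate weights are $0,\dots,n-1$. The Kummer covers of $Y$ are defined over $F^+$, so Poincaré duality gives a totally odd polarization. Thus $H(\chi)$ is a system.

**Theorem 6.1.** *If $H(\chi)$ is irreducible, it is automorphic.*

We shall change $\chi$ one prime at a time. The next proposition keeps the intermediate systems full; we postpone its proof. Let $q$ be a large prime which splits completely in $F^+$, and in $F$ if $n=2$. Put $\Lambda=\mathcal O[[\mathbb Z_q(1)^n]]$.

**Proposition 6.2.** *Let $\chi$ be any $n$-tuple of characters of $\mu_d$. There is a non-zero element of $\Lambda$ with the following property. If it does not vanish at a tuple $\gamma$ of non-trivial finite order characters of $\mathbb Z_q(1)$, then the monodromy group of every member of $H(\chi\gamma)$ contains $\mathrm{SL}_n$.*

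*Proof of Theorem 6.1.* By (A), choose $q$ such that the $q$-adic members of $H(\chi)$ are irreducible over $F(\mu_{q^\infty})$. For $n=2$ all members are irreducible, so we can take $q$ split in $F$ by [BLGGT, Proposition 5.3.2].

Let $p_1,\dots,p_k$ be the primes dividing $d$. Let $\chi^{(j)}$ be the part of $\chi$ of order prime to $p_1\cdots p_j$. Characters of finite order are Zariski dense, so one $\gamma$ satisfies Proposition 6.2 for all the $\chi^{(j)}$. Adjoin the necessary $q$-power roots of unity to $F$. By (1) we have congruences
$$H(\chi)\underset{q}{\equiv}H(\chi\gamma)\underset{p_1}{\equiv}H(\chi^{(1)}\gamma)\underset{p_2}{\equiv}\cdots\underset{p_k}{\equiv}H(\gamma).$$

Over a field with $Q$ elements, $Y$ has $((Q-2)^n-(-1)^n)/(Q-1)$ points. For $Q\equiv1\bmod q$ this is congruent to $(-1)^{n-1}n$. So all traces of $H(\gamma)$ are congruent to $n$ modulo a prime above $q$. As $q>n$, the reduction is trivial. Corollary 5.6 shows that $H(\gamma)$ is automorphic. Theorem 5.1 carries automorphy back along the chain, and we descend to the original field. ∎

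### 6.1 The wild prime

Let $K$ be a completion of $F$ above $q$. Let $b\in\mathbb Z^n$ have entries prime to $q$. The critical points of $f=\prod(1-x_i)^{b_i}$ on $Y$ are given by $x_i=s/(s-b_i)$, where $s$ is a root of
$$g_b(s)=s^n-t\prod(s-b_i).$$
Assume that the roots $s_1,\dots,s_n$ are distinct modulo $q$. Then the critical points are non-degenerate modulo $q$. Let $f_j$ be the critical values. Take $\gamma=(\omega^{b_i})$, where $\omega$ has order $q^a$.

**Lemma 6.3.** *The Weil–Deligne representation of $H(\chi\gamma)$ over $K(\mu_{q^a})$ is a sum of $n$ lines, permuted like the $s_j$. Wild inertia acts on the $j$-th line by $\omega$ composed with the Kummer character of $f_j$.*

*Proof.* By (A) we may use coefficients prime to $q$. Let $U_j$ be the closed polydisc of radius $|q^{a-1}(\zeta_q-1)^q|^{1/2}$ around the $j$-th critical point. On $U_j$ the function $f/f_j$ has a $q^{a-1}$-th root close to $1$. The $\mu_q$-torsor defined by this root has good reduction over a tame extension. The reduction is $z^q-z=Q(u)$, with $Q$ a non-degenerate quadratic form. The sheaves $\mathcal L_{\chi_i}$ are constant and unramified on $U_j$.

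Comparison with the special fibre [Hu] shows that $H_c^{n-1}(U_j)\to H^{n-1}(U_j)$ is an isomorphism of lines, with the stated action. The $U_j$ are disjoint, and the sum of these maps factors through $H_c^{n-1}(Y)$. That space has dimension $n$, so it is the sum of the lines. ∎

This way of isolating cohomology on affinoids is that of Boyarchenko–Weinstein and Mieda. We need two facts about $g_b$.

*(i) The Galois group of $g_b$ over $\overline{\mathbb Q}(b)$ is $S_n$.* The elementary symmetric functions of the $s_j$ are $\kappa e_i(b)$, where $\kappa=t/(t-1)\ne1$. So the $b_i$ and the $s_j$ define two $S_n$-covers of the affine space with coordinates $e_i$. Their branch loci are irreducible. They are distinct, because the discriminant contains both $e_n^{n-1}$ and $e_{n-1}^n$. Hence the covers are linearly disjoint.

By Lang–Weil, every cycle type occurs for some $b$ modulo $q$. Since $[K:\mathbb Q_q]\le2$, every cycle type of a square in $S_n$ occurs for the Frobenius of $K$.

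*(ii) If $m\in\mathbb Z^n$ is non-zero and $\sum m_j=0$, then $\sum m_j\log f_j$ does not vanish on any open set of $b\in\mathbb Z_q^n$.* By criticality, its derivative in $b_1$ is $-\sum m_j\log(b_1-s_j)$. If this vanished, $\prod(b_1-s_j)^{m_j}$ would be constant. Along a divisor above $b_1=0$ exactly one factor vanishes, and by (i) this can be any factor. So $m=0$.

Kummer characters of units in unramified extensions keep their order over the cyclotomic tower. Hence, for general $b$ in any admissible residue class and for large $a$, finitely many given ratios $\prod(\text{line}_j)^{m_j}$ have arbitrarily large order on wild inertia. This persists over every $K(\mu_{q^{a'}})$.

### 6.2 Proof of Proposition 6.2

Work $q$-adically. By (1) and Chebotarev, for $\sigma\in G_{F_\infty}$ the function $\gamma\mapsto\operatorname{tr}H(\chi\gamma)(\sigma)$ is given by an element of $\Lambda$. These elements are the traces of a semisimple representation $\mathbf H$ over an algebraic closure of $\operatorname{Frac}\Lambda$. We show that its projective monodromy group $\mathbf G$ is $\mathrm{PGL}_n$.

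Identities among the traces of $\mathbf H$ specialize to $H(\chi\gamma)$. By the remark ending Section 2, the projective image of $H(\chi\gamma)$ is the same over $F_\infty$ as over a large finite layer. This remains true jointly with any fixed finite quotient. So scale-invariant identities and decompositions pass to the Weil–Deligne representation of Lemma 6.3 over that layer.

Suppose that $\mathbf G$ does not have maximal rank. Then there is $m\neq0$ with $\sum m_j=0$ such that the eigenvalues of every element satisfy $\prod\alpha_j^{m_j}=1$ in some order. By (ii), wild inertia would be a union of at most $n!$ proper open subgroups. This is impossible for a pro-$q$ group with $q>n!$.

So $\mathbf G^0$ is the image of a Levi subgroup, and $G_{F_\infty}$ permutes its blocks. The resulting decomposition into induced representations specializes to every $\gamma$, with the same permutation action.

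First take $b$ with $g_b$ split. The $n$ local characters have ratios of large order, so the decomposition group at $q$ fixes every block. Next take $b$ with any available cycle type. The local irreducible constituents then have the cycle lengths as their dimensions, so the blocks are unions of cycles.

If $n$ is odd or $n=2$, an $n$-cycle is available. Otherwise both $(n-1,1)$ and $(n/2,n/2)$ are available. In each case there is only one block, and $\mathbf G=\mathrm{PGL}_n$.

Thus $\operatorname{ad}^0\mathbf H$ is irreducible, and some Gram determinant of its traces is a non-zero element of $\Lambda$. Where this element does not vanish, $\operatorname{ad}^0H(\chi\gamma)$ is irreducible. The Lie algebra of the projective image is a non-zero submodule, so the monodromy group contains $\mathrm{SL}_n$. The semisimple rank is the same for all members of a system [Hui], so this holds for every member. ∎

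## 7. The Calabi–Yau families

**Theorem 7.1.** *Let $F^+$ be totally real and $\psi,a\in F^+$.*

1. *$V_\psi$ is automorphic if one of its members is irreducible over $F^+(\mu_d)$. This holds if $\psi$ is non-integral at a place prime to $d$, and for all but finitely many $\psi$.*
2. *$V'_a$ is automorphic if its $2$-adic member is irreducible over $F^+(\mu_{2^\infty})$. This holds for all but finitely many $a$.*

*Proof.* (1) Over $F^+(\mu_d)$, the system $V_\psi$ is a character twist of $H(\chi)$. Here $t=\psi^{-d}$ and $\chi$ consists of all non-trivial characters of $\mu_d$ [Ka2]. Apply Theorem 6.1 and solvable descent. A place prime to $d$ at which $\psi$ is non-integral is a Steinberg place, so Lemma 2.1 gives irreducibility.

(2) We use the fibre product construction from [HSGS, §5]. The threefold $X_a$ is birational to the fibre product of the two pencils of cubics
$$(x_0+x_1+x_2)\Big(\frac1{x_0}+\frac1{x_1}+\frac1{x_2}\Big)=u=(x_3+x_4+x_5)\Big(\frac1{x_3}+\frac1{x_4}+\frac a{x_5}\Big).$$
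They are smooth over the complement $U$ of $u=0,1,9,a,(2\pm\sqrt a)^2,\infty$.

On the second pencil, the involutions $x_3\leftrightarrow x_4$ and $(x_3,x_4,x_5)\mapsto(1/x_3,1/x_4,a/x_5)$ generate a Klein four-group. Such a group contains a translation of order two. The same applies to the first pencil. So both Jacobians have a rational $2$-torsion point.

It follows that the composition factors of the mod $2$ cohomology of the smooth fibre product occur in $H^*(U,\mathbb F_2)$. Galois acts on this through a group of order at most $2$, so they are trivial. Now $V'_a$ is irreducible and contains a class of type $(3,0)$. Hence it injects into the cohomology of every dense open set, and its reduction is trivial. Apply Corollary 5.6 over $F^+(i)$ and descend.

Finally, both families have a point of maximally unipotent monodromy. So every open subgroup of the geometric monodromy group acts irreducibly. By [CT], for all but finitely many parameters in $F^+$ the Galois image is open in the arithmetic monodromy group. The irreducibility hypotheses then hold. ∎

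**Remark 7.2.** By rigidity, the proof of (1) applies to every hypergeometric family with maximally unipotent monodromy. This includes the fourteen families of Calabi–Yau threefolds. Over $\mathbb Q$, the resulting representations of $\mathrm{GL}_4$ are of symplectic type. By Arthur's classification they come from Siegel cusp forms of weight $3$.

**Remark 7.3.** We have not treated the fibres which fail the irreducibility hypotheses. Nor do we prove the modularity of every Calabi–Yau threefold with $h^{2,1}=1$. When the monodromy of such a threefold is full, Theorem 5.1 reduces its modularity to finding one full automorphic lift, of weight zero, of its cohomology modulo a single prime.
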